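\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\od}{\operatorname{od}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hd}[1]{\par\medskip\noindent\textbf{#1.}\ }
\newcommand{\step}[1]{\par\smallskip\noindent\textsl{Step #1.}\ }
\newenvironment{stm}[1]{\hd{#1}\itshape}{\par\smallskip}

\title[Lifting smooth curves over invariants]{Lifting smooth curves over invariants\\ without a nonflatness condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the representations of compact Lie groups for which every smooth curve in the orbit space has a smooth lift. For all other representations there are always twice differentiable lifts, but in general none of class $C^2$. In particular, every nonnegative smooth function on the line is a sum of two squares of smooth functions.
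\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth function $f\ge0$ on $\R$ need not be the square of a $C^2$ function, see \cite{BBCP}. Are there two smooth functions with $f=g^2+h^2$? Bony \cite{Bony} proved that $g$ and $h$ can be chosen $C^p$ for any given finite $p$. For $p=\infty$ a counterexample is attributed to P.~Cohen in \cite{BCR}, but none has been published. Korobenko and Sawyer \cite{KS} list the question as open, even if any finite number of squares is allowed.

What is sought here is a lift of $f$ through the invariant $x^2+y^2$ of the rotation group of the plane. The general problem is due to Alekseevsky, Kriegl, Losik, and Michor \cite{AKLM}. A compact Lie group $G$ acts orthogonally on $V$, the components of $\si:V\to\R^n$ generate the invariant polynomials, and $c$ is a smooth curve in $\si(V)\subset\R^n$. One asks for a smooth $\bar c$ in $V$ with $\si\circ\bar c=c$. The main theorem of \cite{AKLM} provides it under a nonflatness condition, which excludes contact of infinite order with more singular strata. Without such a condition, the best general result we know is that of Parusi\'nski and Rainer \cite{PR}: curves of class $C^d$ have $C^1$ lifts, where $d$ is the largest degree of the generators. Twice differentiable lifts were known for finite groups and polar representations \cite{III,PR}, and the general case was set as a goal in \cite{II}.

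In this paper we find the optimal regularity for every representation. We call a representation \emph{slice-connected} if each isotropy group has the same orbits in its slice representation as its identity component.
\begin{itemize}
\item For a slice-connected representation \emph{every} smooth curve has a smooth lift, and every polynomial curve has a polynomial lift. Either property characterizes these representations (Theorem 6.3).
\item For any other representation some smooth curve has no $C^2$ lift. But for all representations, curves of class $C^{2d}$ have twice differentiable lifts (Theorem 7.2).
\end{itemize}
So the opening question has a positive answer. Likewise, each smooth curve of monic polynomials with all roots real is the characteristic polynomial of a smooth curve of symmetric matrices (6.4). For an arbitrary representation, nonflatness is needed only along the strata whose slice representation is not slice-connected (6.5). Our lifts are in general not orthogonal to the orbits, and we do not treat the questions on orthogonal lifts raised in \cite{AKLM}.

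The proof first lifts holomorphic curves, with bounds that come from the maximum principle. On short intervals a smooth curve is very close to a holomorphic one, which yields approximate lifts. An iteration of Nash--Moser type makes these converge.

Two cases of the polynomial statement were known. One is Hanselka's theorem on symmetric matrices \cite{Ha}. The other is the factorization of semidefinite matrix polynomials by Blekherman, Plaumann, Sinn, and Vinzant, see \cite{HS}. The induction over slices comes from \cite{AKLM}. Other borrowed ideas are credited where they are used.

\section{Orbits, slices, and invariants}

\hd{2.1. The setting}
We write $G^0$ for the identity component of $G$ and $\mathfrak g$ for its Lie algebra. The generators $\si_1,\dots,\si_n$ of $\R[V]^G$ are homogeneous of degrees $d_i\le d$. Their choice does not affect the lifting problem, and we assume $\si_1(v)=\langle v,v\rangle$. Then $|\si_i|\le C\si_1^{d_i/2}$ on $V$. For a scalar $\lambda$ put $\lambda\cdot y=(\lambda^{d_i}y_i)_i$, so that $\si(\lambda v)=\lambda\cdot\si(v)$. The \emph{orbit distance} is
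$$\od(x,x')=\od_G(x,x')=\min_{g\in G}|x-gx'|.$$
We use it also for points of $\si(V)=V/G$.

For curves let $\|P\|_k=\max_{j\le k}\sup|P^{(j)}|$. We freely use the interpolation inequalities between these norms. We also use the estimate $\|\Phi\circ P\|_k\le C(1+\|P\|_k)$, for smooth $\Phi$ and $P$ with values in a fixed compact set.

From \cite{BCR} we take the Tarski--Seidenberg theorem and the {\L}ojasiewicz inequality. The latter gives $\od(x,x')\le C|\si(x)-\si(x')|^\theta$ on bounded sets, for some $\theta>0$. The former has this consequence.
\begin{enumerate}
\item[(1)] Suppose that a semialgebraic property of pairs $(\ep,\eta)$ holds, for each $\ep>0$, for all small $\eta>0$. Then there is $N$ such that it holds whenever $\ep$ is small and $0<\eta\le\ep^N$.
\end{enumerate}

\hd{2.2. Slices}
Let $N_v=(\mathfrak g v)^\perp$ be the slice representation of the isotropy group $G_v$, and let $\mathfrak m$ be a complement of $\mathfrak g_v$ in $\mathfrak g$. By the slice theorem,
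$$\mathfrak m\times N_v\ni(X,w)\mapsto \exp(X)(v+w)$$
gives coordinates on a ball around $v$. Points of one $G$-orbit have their $w$-components in one $G_v$-orbit. The concentric ball of a quarter of the radius will be called a \emph{slice chart}. For $x,x'$ in a slice chart, the point of $Gx'$ nearest to $x$ lies in the big ball, whence
$$\od_G(x,x')\le\od_{G_v}(w,w')\le C\od_G(x,x').$$
The first inequality holds for arbitrary $(X,w)$ and $(X',w')$. We cover the unit sphere by finitely many slice charts with centers on it.

The fixed subspace $V^G$ splits off as a factor of the orbit space. If $V^G=0$ and $v\ne0$, then $G_v$ is \emph{smaller} than $G$: it has lower dimension, or the same dimension and fewer components. For connected $G$ the dimension drops.

Let $\tau$ consist of generators of $\R[N_v]^{G_v}$. They can be taken of degrees at most $d$, see \cite{III,PR}. By \cite[3.5]{AKLM} there is a smooth $h$ with $\tau(w)=h(\si(v+w))$ for small $w$. Local lifts of a curve $c$ near $\si(v)$ correspond, via a slice chart, to local lifts of the \emph{reduced curve} $h\circ c$.

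\hd{2.3. Slice-connected representations}
By definition, $G_v$ and $G_v^0$ have the same orbits in $N_v$ for all $v\in V$. For $v=0$ this says that $G$ and $G^0$ have the same orbits and the same invariants, so we may replace $G$ by $G^0$. The slice representations of $(G_v,N_v)$ are those of $(G,V)$ at points near $v$. Hence $(G_v^0,N_v)$ is again slice-connected, and it has the orbit distance of $G_v$. This allows induction on $\dim G$ among slice-connected representations of connected groups.

\begin{stm}{2.4. Lemma}
For any representation, a curve on an open interval with local smooth (twice differentiable) lifts has a global one.
\end{stm}

\begin{proof}
In the overlap of two local lifts choose $t_1$ where the isotropy group is as small as possible. Multiply the second lift by a constant in $G$, so that both pass through the same $v$ at $t_1$. Near $t_1$ the orbit type is constant, so the $w$-components are fixed by $G_v$ and therefore coincide. Join the $X$-components with a cutoff function. Continue to the right and to the left along a locally finite cover.
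\end{proof}

\hd{2.5. Complexification}
Let $G$ be connected. Its complexification $G_\C$ acts on $V_\C$, and $Z=\si(V_\C)\subset\C^n$ is the Zariski closure of $\si(V)$. On $V_\C$ the norm is Hermitian and $\langle\ ,\ \rangle$ is bilinear. We shall use the following results.
\begin{enumerate}
\item[(1)] \cite{KN,Sch2} Each fiber $\si^{-1}(y)$ contains exactly one closed orbit, and it lies in the closure of every orbit of the fiber. The vectors of least norm $m(y)$ in the fiber belong to it; they are the zeros of the moment map in the fiber. The function $m$ is continuous. For $y\in\si(V)$ we have $m(y)^2=y_1$, since $|v|^2\ge|\langle v,v\rangle|$.
\item[(2)] \cite{Luna} Let $v$ have a closed orbit, with isotropy group $H$ and slice representation $N$. Then $w\mapsto\si(v+w)$ induces a biholomorphism of germs $(N/\!\!/H,0)\to(Z,\si(v))$. The conjugacy class of $H$ divides $Z$ into finitely many locally closed strata. Over a stratum the closed orbits form a holomorphic bundle with fiber $G_\C/H$ and structure group $N_{G_\C}(H)/H$.
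\item[(3)] \cite[\S5]{Sch1} Each such $(H,N)$ is isomorphic to the complexification of a slice representation $(G_x,N_x)$ with $x\in V$.
\item[(4)] \cite{Gr} Holomorphic principal bundles over a simply connected plane domain are trivial.
\item[(5)] \cite[Chapter 8]{PS} Each smooth loop $k:S^1\to G_\C$ is a product $k=ug$. Here $u$ is a loop in $G$, and $g$ extends to a holomorphic mapping of the disc into $G_\C$.
\end{enumerate}

\section{Lifting holomorphic curves over invariants}

In this section $G$ is connected. The first lemma is an analogue of the spectral factorization of a positive function; compare Donaldson \cite{Do}.

\begin{stm}{3.1. Lemma. Minimal lifts}
Let $\Omega$ be a Jordan domain, let $P$ be holomorphic near $\overline\Omega$ with values in $V_\C$, and let $f=\si\circ P$. Then $f$ has a holomorphic lift $P^*$ on $\Omega$ with
$$\limsup_{z\to\zeta}|P^*(z)|\le m(f(\zeta))\qquad\text{for all }\zeta\in\partial\Omega.$$
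In particular $|P^*|\le\max_{\partial\Omega}m\circ f$.
\end{stm}

\begin{proof}
By a conformal mapping we may assume that $\Omega$ is the unit disc and that $P$ is continuous on its closure. For $\ep>0$ consider the open set of all $(\zeta,k)\in S^1\times G_\C$ with $|kP(\zeta)|<m(f(\zeta))+\ep$. Its fibers are nonempty by 2.5(1). They are connected, since $G$ is connected and $s\mapsto|\exp(isX)v|^2$ is convex for $X\in\mathfrak g$. So there is a smooth section $k(\zeta)$: choose it constant on small arcs, and join the constants by paths in the fibers.

Write $k=ug$ as in 2.5(5). Then $gP$ is a lift of $f$, and $|gP|=|kP|$ on $S^1$. Hence $|gP|\le h+\ep$ on the disc, where $h$ is the harmonic extension of $m\circ f|_{S^1}$. Let $\ep\to0$ and apply Montel's theorem.
\end{proof}

\begin{stm}{3.2. Lemma. Patching}
Let $\Omega$ be a simply connected domain and let $f:\Omega\to Z$ be holomorphic, with local holomorphic lifts everywhere. Then $f$ has a holomorphic lift near each compact subset of $\Omega$.
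\end{stm}

\begin{proof}
We may assume that $\Omega$ is a rectangle. Outside a discrete set $\Sigma$ the values of $f$ lie in one stratum, with closed orbits $G_\C/H$ of dimension $r$, say. Call a lift \emph{closed} if it runs through closed orbits outside $\Sigma$.

Closed local lifts exist. Indeed, apply 3.1 to a small disc whose boundary misses $\Sigma$. The cluster values of $P^*$ at the boundary have least norm in their fibers, so their orbits have dimension $r$. Thus all minors of size $r+1$ of the linear mapping $X\mapsto XP^*(z)$ tend to $0$ at the boundary, and they vanish identically. For $z\notin\Sigma$ the orbit of $P^*(z)$ then has dimension at most $r$, so it is the closed one.

Let $P_1,P_2$ be closed lifts near two closed rectangles with a common edge that misses $\Sigma$. Let $U$ be a thin rectangle around this edge. By 2.5(2) and (4), the bundle of closed orbits over $U$ is equivariantly trivial, and the resulting mappings $P_j:U\to G_\C/H$ lift to $G_\C$. So $P_1=gP_2$ for a holomorphic $g:U\to G_\C$. By 2.5(4) again, $g=g_1^{-1}g_2$ with $g_j$ holomorphic near the $j$-th rectangle. Then $g_1P_1$ and $g_2P_2$ form a closed lift near the union.

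Now take a fine grid whose edges miss $\Sigma$. Merge its cells into rows, and then merge the rows.
\end{proof}

Fix a maximal torus $T\subset G$ and put $\mathfrak a=i\mathfrak t$. The weights $\lambda$ of $V_\C$ are real linear forms on $\mathfrak a$, and we write $v=\sum v_\lambda$ for the decomposition into weight vectors. For $x\in\mathfrak a$ and $t>0$ let $t^x=\exp(x\log t)$. The next lemma is close to the valuative criterion of \cite{BIS}. Its proof follows the ideas of Moy and Prasad \cite{MP}.

\begin{stm}{3.3. Lemma. Meromorphic lifts}
Each holomorphic germ $f:(\C,0)\to Z$ has a meromorphic lift $v$ such that, for some $x\in\mathfrak a$,
$$\ord v_\lambda+\lambda(x)\ge0\qquad\text{for all weights }\lambda.$$
\end{stm}

\begin{proof}
The field $F$ of meromorphic germs has cohomological dimension one. So every homogeneous space of a connected linear group over $F$ has an $F$-point \cite[III, \S2.4]{Se}. Apply this to the closed orbit in the fiber over $f\in Z(F)$, which is defined over $F$ by its uniqueness. We obtain a meromorphic lift $v$. For $k\in G_\C(F)$ and $x\in\mathfrak a$ put
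$$r(k,x)=\min_\lambda\bigl(\ord(kv)_\lambda+\lambda(x)\bigr).$$
Suppose that $r(k,x)<0$ always. For fixed $k$, maximizing over $x$ is a linear program. By duality its value is a convex combination of the integers $\ord(kv)_\lambda$, with rational coefficients from a finite list which depends only on the weights. So $r(k,x)$ attains a maximum $r<0$. Changing $v$, we may assume that it does so at $(1,x)$.

Let $w=\lim_{t\to0+}t^{-r}t^xv(t)$. Then $\si(w)=\lim t^{-r}\cdot f(t)=0$. Moreover $\gamma w=e^{2\pi ir}w$ for $\gamma=\exp(2\pi ix)\in T$. Let $H$ be the identity component of the centralizer of $\gamma$ in $G_\C$, and let $w'$ be a vector of least norm in $\overline{Hw}$. It is again an eigenvector of $\gamma$, so its moment in $\mathfrak g^*$ is fixed by $\gamma$. The moment also vanishes on the fixed subalgebra $\mathfrak g^\gamma$, by minimality. Hence it is zero, and $w'=0$ by 2.5(1).

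By the Hilbert--Mumford criterion there are now $h\in H$ and $y\in\mathfrak a$ with $\lambda(y)>0$ whenever $(hw)_\lambda\ne0$. Since $h$ commutes with $\gamma$, the curve $k(t)=t^{-x}ht^x$ involves only integer powers of $t$, so $k\in G_\C(F)$. We have $t^{-r}t^xkv\to hw$. Thus $r(k,x+\ep y)>r$ for small $\ep>0$, a contradiction.
\end{proof}

\begin{stm}{3.4. Theorem. Holomorphic lifts}
Let the representation be slice-connected. Then each holomorphic $f:\Omega\to Z$ on a simply connected domain has a holomorphic lift near each compact subset of $\Omega$.
\end{stm}

\begin{proof}
We use induction on $\dim G$, and we may assume $V^G=0$ and $V\ne0$. By 3.2 it suffices to lift the germ of $f$ at a point, say at $0$.

\step1 Let $f(0)\ne0$. By 2.5(2) and (3) the germ corresponds to a germ in the quotient of a complexified slice representation $(G_x,N_x)$ with $\dim G_x<\dim G$. Since $G_x$ and $G_x^0$ have the same invariants, it lifts by induction.

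\step2 Let $f(0)=0$, and take $v$ and $x$ from 3.3. We may assume that $\lambda(x)$ is an integer for some weight $\lambda$. Otherwise move $x$ until this first happens; the inequalities of 3.3 persist up to that moment. Let $e\ne0$ be a vector of weight $\lambda$, real if $\lambda=0$. Put
$$v_\ep(t)=v(t)+\ep\bigl(t^{-\lambda(x)}e+t^{\lambda(x)}\bar e\bigr),\qquad f_\ep=\si\circ v_\ep .$$
For $t\to0+$ the curve $t^xv_\ep(t)$ tends to $v_0+\ep(e+\bar e)$, where $v_0$ does not depend on $\ep$. So the meromorphic germ $f_\ep$ is holomorphic at $0$. The first component of $f_\ep(0)$ is a quadratic polynomial in $\ep$ with leading coefficient $|e+\bar e|^2\ne0$. Hence $f_\ep(0)\ne0$ for small $\ep\ne0$.

Fix a disc around $0$ on which $v$ has no other pole. There $f_\ep$ has local lifts: at $0$ by step 1, and elsewhere $v_\ep$ is one. Moreover $f_\ep$ is polynomial in $\ep$, so $f_\ep\to f$ locally uniformly. By 3.2 and 3.1 the $f_\ep$ have uniformly bounded lifts on a fixed smaller disc. A limit of these lifts $f$.
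\end{proof}

\begin{stm}{3.5. Corollary. Real lifts}
Let the representation be slice-connected.
\begin{enumerate}
\item[(1)] Let $f:\{|z|<1\}\to Z$ be holomorphic, with values in $\si(V)$ for real $z$. Then $f$ has a holomorphic lift $Q$ on $\{|z|<\frac12\}$ with values in $V$ for real $z$, and $|Q|\le\sup m\circ f$.
\item[(2)] Each polynomial curve $c:\R\to\si(V)$ has a polynomial lift to $V$.
\end{enumerate}
\end{stm}

\begin{proof}
(1) Apply 3.4 and 3.1 to the upper half of the disc of radius $\frac12$. As $z$ tends to a point $t$ of the diameter, 2.5(1) gives
$$\limsup\,2|\operatorname{Im}P^*(z)|^2=\limsup\bigl(|P^*(z)|^2-\operatorname{Re}f_1(z)\bigr)\le m(f(t))^2-f_1(t)=0 .$$
So $P^*$ extends by Schwarz reflection.

(2) For large $k$ the curve $(z+i)^{-k}\cdot c(z)$ is holomorphic on the Riemann sphere minus $\{-i\}$. Let $P^*$ be a minimal lift of it on the upper half plane. As before, $(z+i)^kP^*$ extends by reflection to an entire lift of $c$ which is real on $\R$. It has polynomial growth.
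\end{proof}

\section{Approximating smooth curves by holomorphic ones}

Taylor polynomials of a curve in $\si(V)$ usually leave $Z$. We correct them with the division trick from the proof of Artin's approximation theorem \cite{Ar}.

\begin{stm}{4.1. Lemma}
Let $c:\R\to\si(V)$ be smooth with compact support, and let $M\in\mathbb N$. For all small $r>0$ and all $t\in\R$ there is a holomorphic $f:\{|z|<1\}\to Z$ with $|f-c(t)|\le1$ and
$$f(s)\in\si(V),\qquad |f(s)-c(t+rs)|\le r^M\qquad\text{for }-1<s<1 .$$
\end{stm}

\begin{proof}
Suppose that this fails for a sequence $(r_\nu,t_\nu)$ with $r_\nu\to0$. We fix a free ultrafilter, drop the index, and understand all estimates to hold for a set of indices in the ultrafilter. Put $S=\si(V)$ and $u(s)=c(t+rs)$ for $|s|\le1$. Let $T_K$ be the Taylor polynomial of $u$ of degree less than $K$. Its coefficient of $z^j$ is $O(r^j)$, and $u-T_K=O(r^K)$. Let $B\subset\C^n$ be the closed ball of radius $\sup|c|+2$.

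\step1 Let $\mathfrak p$ be the ideal of real polynomials $F$ with $\sup|F\circ u|=O(r^K)$ for all $K$. It is prime. Indeed, let $\sup|F_j\circ u|\ge r^a$ for $j=1,2$. Replace $u$ by $T_{2a+1}$ and use the equivalence of norms on polynomials of bounded degree. This gives $\sup|(F_1F_2)\circ u|\ge r^{2a}/C$.

Let $Y\subset Z$ be the complex zero set of $\mathfrak p$, of dimension $k$. Apply the {\L}ojasiewicz inequality to generators of $\mathfrak p$. We get $\theta>0$ such that for each $K$
\begin{equation}\tag{1}
\dist(T_K(z),Y)=O(r^{\theta K}),\qquad \dist(T_K(s),S\cap Y)=O(r^{\theta K}),
\end{equation}
for complex $|z|\le1$ and real $|s|\le1$.

\step2 There are $k$ coordinates $y_I$ and a real polynomial $\Delta\notin\mathfrak p$ such that $y\mapsto y_I$ is locally biholomorphic on $Y\setminus\{\Delta=0\}$. The boundary of $S\cap Y$ in $Y\cap\R^n$ has dimension less than $k$, so we may assume that $\Delta$ vanishes on it. Let $\pi(x)$ be the point of $\{y\in Y:y_I=x_I\}$ nearest to $x$.

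Given $\delta>0$, compactness shows that all small $\eta>0$ have the following property.
\begin{itemize}
\item If $x\in B$, $|\Delta(x)|\ge\delta$, and $\dist(x,Y)\le\eta$, then $\pi$ is well defined and holomorphic near $x$, and $|\pi(x)-x|\le\dist(x,Y)/\eta$.
\item If moreover $x$ is real and $\dist(x,S\cap Y)\le\eta$, then $\pi(x)\in S$.
\end{itemize}
The property is semialgebraic. By 2.1(1) we may take $\eta=\kappa\delta^L$, with fixed $\kappa>0$ and $L\in\mathbb N$.

\step3 Choose an integer $a$ with $\sup|\Delta\circ u|\ge r^a$. Put $K_0=L(9a+1)+M+2$ and $D=\max(K_0,aL)$. Let $K>K_0$ and $\varphi=\Delta\circ T_K$. Then $\varphi$ is bounded on $\{|z|\le1/r\}$, and $|\varphi|\ge r^a/2$ somewhere in $[-1,1]$. By Jensen's formula $\varphi$ has at most $a$ zeros in $\{|z|\le2\}$. Let $W$ be the monic real polynomial with these zeros. The quotient $\varphi/W$ is bounded on $\{|z|\le3\}$ and has no zeros in $\{|z|\le2\}$. Harnack's inequality for $\log(C/|\varphi/W|)$ gives $|\varphi|\ge r^{9a+1}|W|$ for $|z|\le1$.

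Divide $T_K-T_{K_0}$ by $W^L$. The quotient $U$ has coefficients $O(r^{K_0})$. The real polynomial curve $A=T_K-W^LU$ has degree at most $D$, and $D$ is \emph{independent of $K$}. For $|z|\le1$ we have $|A-T_K|\le Cr^{M+2}|\varphi|^L$. Hence $|\Delta\circ A|\ge|\varphi|/2$, and
\begin{equation}\tag{2}
|A-T_K|\le r^{M+1}|\Delta\circ A|^L .
\end{equation}

\step4 Consider the compact set of pairs $(A,\tau)$, where $\tau\in[0,1]$ and $A$ is a real polynomial curve of degree at most $D$ mapping the closed unit disc into $B$. Let $\psi(A,\tau)$ be the maximum of $0$ and of the numbers
$$\dist(A(z),Y)-\tau|\Delta(A(z))|^L,\qquad \dist(A(s),S\cap Y)-\tau|\Delta(A(s))|^L,$$
for complex $|z|\le1$ and real $|s|\le1$. This function is continuous and semialgebraic. For the curve of step 3, (1) and (2) give $\psi(A,r^{M+1})=O(r^{\theta K})$. The {\L}ojasiewicz exponent of $\psi$ does not depend on $K$. So for $K$ large there is a zero $(A^*,\tau)$ of $\psi$ within distance $r^{M+1}$ of $(A,r^{M+1})$.

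If $\Delta\circ A^*\equiv0$, put $f=A^*$. Otherwise step 2 shows that $f=\pi\circ A^*$ is holomorphic off the zeros of $\Delta\circ A^*$, with $|f-A^*|\le\tau/\kappa$. So it extends across them. In both cases $f$ maps the disc into $Y$ and its diameter into $S$, and $f-T_K=O(r^{M+1})$. This contradicts the choice of the sequence.
\end{proof}

\section{Gluing and aligning of lifts}

In this section $G$ is connected and the representation is slice-connected. All curves are smooth, with values in $V$.

\begin{stm}{5.1. Gluing Lemma}
For $1\le p\le q$ there is a constant $C$ with the following property. Let $R_0,R_1$ be curves on $[0,1]$ with
$$\|R_i\|_p\le1,\qquad\|R_i\|_q\le\Lambda,\qquad|R_0-R_1|\le\delta,\qquad\od(R_0,R_1)\le\eta,$$
where $\Lambda\ge1$. Then there is a curve $R$, equal to $R_0$ near $0$ and to $R_1$ near $1$, with
$$\|R\|_p\le C,\qquad\|R\|_q\le C\Lambda,\qquad|R-R_0|\le C\delta,\qquad\od(R,R_0)\le C\eta .$$
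\end{stm}

\begin{proof}
We use induction on $\dim G$. It suffices to make the transition on some subinterval. The components in $V^G$ differ by at most $\eta$, so we join them linearly with a cutoff function. Thus let $V^G=0$. Let $\mu>0$ be the maximum of $|R_0|$ and $|R_1|$. By symmetry we may assume $\mu=|R_0(t_0)|$.

\step1 Put $\ell=\max\{\mu^{1/p},(\mu/\Lambda)^{1/q}\}\le1$. Restrict to an interval of length $\ell$ containing $t_0$, rescale it to unit length, and divide the curves by $\mu$. The new curves are bounded by $1$, and their $q$-th derivatives by $\Lambda'=\Lambda\ell^q/\mu\ge1$. Either $\Lambda'=1$, or their $p$-th derivatives are bounded by $\ell^p/\mu=1$. So they satisfy the hypotheses up to a constant factor, with $\Lambda'$, $\delta/\mu$, $\eta/\mu$. The conclusion for them scales back to the one we want, since $\mu\ell^{-p}\le1$ and $\mu\ell^{-q}\Lambda'=\Lambda$. Hence we may assume that $R_0(t_0)$ is a unit vector and $\|R_i\|_p\le C$.

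\step2 Choose $\kappa>0$ such that each ball of radius $3\kappa$ around a unit vector lies in one of our slice charts. If $\eta\ge\kappa$, linear interpolation does it. Otherwise there is $Y\in\mathfrak g$ with $|Y|\le C$ and $|\exp(Y)R_1(t_0)-R_0(t_0)|\le\kappa$. If $\delta\le\kappa$ we take $Y=0$; thus always $|Y|\le C\delta$.

On an interval of fixed length containing $t_0$, the curves $R_0$ and $\exp(Y)R_1$ stay in one slice chart. By 2.2 their components satisfy the hypotheses up to constant factors. On the left half of this interval, join the $X$-components linearly and the $w$-components by the induction hypothesis for $(G_v^0,N_v)$. On the right half use $\exp(\chi(t)Y)R_1(t)$, where the cutoff $\chi$ goes from $1$ to $0$.
\end{proof}

Step 1 of the next proof is the argument of \cite[3.8]{AKLM}, carried out for jets.

\begin{stm}{5.2. Lemma. Aligning jets}
For $l,e\in\mathbb N$ there is $N$ such that the following holds for small $\ep$. Let $P,Q$ be curves on $\R$ with $\|P\|_l,\|Q\|_l\le1/\ep$ and $\od(P,Q)\le\ep^N$. Let $S\subset\R$ have at most $e$ points. Then there are a number $\lambda\in[\ep^{-1},\ep^{-N}]$ and curves $g_s(t)=g_s(s)\exp X_s(t-s)$ in $G$, for $s\in S$, such that
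\begin{enumerate}
\item[(1)] $X_s$ is a polynomial in $\mathfrak g$ of degree less than $l$, with $X_s(0)=0$ and with coefficients of norm at most $\lambda$;
\item[(2)] $|(g_sQ-P)^{(j)}(s)|<\lambda^{-l}$ for $j<l$.
\end{enumerate}
\end{stm}

\begin{proof}
\textsl{Step 1.} We claim: if $\od(P(t),Q(t))=O(|t|^l)$ at $0$, then $gQ-P=O(|t|^l)$ for some smooth germ $g$ in $G$. We use induction on $\dim G$ and on $l$; the case $l=0$ is trivial. We may assume $V^G=0$. If $P(0)=0$, then $Q(0)=0$, and we pass to $P/t$, $Q/t$, and $l-1$. If $P(0)=v\ne0$, we may assume $Q(0)=v$. Write $P=\exp(X)(v+w)$ and $Q=\exp(X')(v+w')$. By 2.2 and induction there is a germ $h$ in $G_v^0$ with $hw'-w=O(|t|^l)$. Take $g=\exp(X)h\exp(-X')$.

\step2 Conditions (1) and (2) involve only the Taylor polynomials $P_s,Q_s$ of degree less than $l$ at the points $s$. If $\od(P,Q)\le\eta$, their coefficients are bounded by $1/\ep$, and
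$$\od(P_s(t),Q_s(t))\le2|t|^l/\ep+\eta\qquad\text{for }|t|\le1 .$$
Let $\mathcal K(\ep,\eta)$ be the compact set of all $e$-tuples of such pairs of polynomials. Let $\mathcal O_\lambda$ be the open set of tuples for which (1) and (2) can be achieved with the given $\lambda$. By step 1, each element of $\mathcal K(\ep,0)$ lies in $\mathcal O_\lambda$ for all large $\lambda$. By compactness, for all small $\eta$ the set $\mathcal K(\ep,\eta)$ is covered by the $\mathcal O_\lambda$ with $1/\ep\le\lambda\le1/\eta$. This property of $(\ep,\eta)$ is semialgebraic, because the image of $G$ in $O(V)$ is real algebraic. Apply 2.1(1).
\end{proof}

In the next statement it is essential that $N$ does not depend on $q$.

\begin{stm}{5.3. Proposition. Aligning curves}
For each $p$ there is $N>p$, and for each $q\ge N$ there are $B$ and $\ep_0>0$, such that the following holds. Let $\ep\le\ep_0$ and $\Lambda\ge1/\ep$, and let $P,Q$ be curves on $\R$ with
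$$\|P\|_N,\|Q\|_N\le1/\ep,\qquad\|P\|_q,\|Q\|_q\le\Lambda,\qquad\od(P,Q)\le\ep^N .$$
Then there is a curve $R$ with $\si\circ R=\si\circ Q$, $\|R-P\|_p\le\ep$, and $\|R\|_q\le\Lambda^B$.
\end{stm}

\begin{proof}
We use induction on $\dim G$. For large $N$ the components of $P$ and $Q$ in $V^G$ are $\ep^2$-close in $C^p$, by interpolation. So we assume $V^G=0$ and prove $\|R-P\|_p\le\ep^2$.

Call a quantity \emph{moderate} if it is bounded by a power of $\Lambda$ whose exponent depends only on $p$, $q$, and the representation. An interval $J$ is \emph{$(k,r)$-good} if it carries a lift $R$ of $\si\circ Q$ with $\|R-P\|_k\le r^k$ and moderate $\|R\|_q$. Put $k^+=4k+3$ and $I(t,r)=[t-r,t+r]$. Below, $\ep^a\le r\le\ep$, and $N$ is large in terms of $k$ and $a$. Only finitely many $k$ and $a$ will occur, depending on $p$ but not on $q$. Constants are absorbed by decreasing $\ep_0$.

\step1 \emph{If $I(t,r)$ is $(k^+,r)$-good for all $t\in J$, then $J$ is $(k,r)$-good.}

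Take points $t_j\in J$ with spacing $r$. On $[t_j,t_{j+1}]$ we have two lifts, bounded by $2/r$ in $C^{2k}$ and within $r^{k^+}$ of $P$. Rescale to unit length and glue them by 5.1, with the orders $2k$ and $q$ and with $\eta=0$. In the rescaled variable, $R-P$ is bounded by $Cr^{k^+}$, and by $C/r$ in $C^{2k}$. So it is bounded by $Cr^{2k+1}$ in $C^k$. In the original variable $\|R-P\|_k\le Cr^{k+1}\le r^k$, and $\|R\|_q$ is moderate.

\step2 \emph{If $|P|\ge r$ on $J$, then $J$ is $(k,r)$-good.}

By step 1 it suffices to show that $I(t,r^3)$ is $(k^+,r^3)$-good for $t\in J$. Put $\mu=|P(t)|$, and multiply $Q$ by a constant in $G$ so that $|Q(t)-P(t)|\le\ep^N$. On $I(t,2r^3)$ both $P/\mu$ and $Q/\mu$ stay within $3r$ of a unit vector. So they lie in one slice chart:
$$P=\mu\exp(X)(v+w),\qquad Q=\mu\exp(X')(v+w').$$
Let $\chi$ be a cutoff on the scale $r^3$, equal to $1$ on $I(t,r^3)$ and supported in $I(t,2r^3)$. Let $N'$ be the number which the induction hypothesis assigns to the order $k^+$, for the finitely many $(G_v^0,N_v)$. The $C^{N'}$ norms of $X$, $\chi w$, $\chi w'$ are at most $r^{-b}$, where $b$ depends only on $N'$. Their $C^q$ norms are moderate. By 2.2, $\od(\chi w,\chi w')\le C\ep^N/r$.

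Put $\ep'=r^{(b+3)k^++2}$. For large $N$ the induction hypothesis applies to $\chi w$ and $\chi w'$, with $\ep'$ in place of $\ep$. It yields a curve $w''$. Then $R=\mu\exp(X)(v+w'')$ is a lift of $\si\circ Q$ on $I(t,r^3)$ with moderate $C^q$ norm, and
$$\|R-P\|_{k^+}\le C\ep^{-1}r^{-bk^+}\ep'\le r^{3k^+}.$$

\step3 \emph{Each interval $I=I(t_0,\ep)$ is $(k,\ep)$-good.}

Put $l=2k+2$. Suppose first that $|P^{(j)}(t_0)|<(8\ep)^{l-j}/\ep$ for all $j<l$. Then $|P|,|Q|\le C\ep^{l-1}$ on $I$. By interpolation both curves have $C^k$ norm at most $C\ep^{k+1}$ on $I$, and we take $R=Q$.

Otherwise let $j<l$ be the largest index for which this inequality fails. Let $\varphi$ be the component of $P$ in the direction of $P^{(j)}(t_0)$. Taylor's formula and $e^{1/4}-1<\frac12$ give
$$\varphi^{(j)}\ge\tfrac12(8\ep)^{l-j}/\ep\ge\ep^l\qquad\text{on }I(t_0,2\ep).$$
Let $S$ consist of the end points of this interval and the zeros of $\varphi,\dots,\varphi^{(j-1)}$ in it. By Rolle's theorem $S$ has at most $l^2+2$ points. Between them none of these derivatives changes sign, and $j$ integrations give
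\begin{equation}\tag{1}
|P(t)|\ge|\varphi(t)|\ge\ep^l\dist(t,S)^l/C\qquad\text{on }I(t_0,2\ep).
\end{equation}
Apply 5.2 to $S$ with the order $l'=4k^++2$, and put $r=\lambda^{-2}$. By step 1 it suffices to show that $I(t,r)$ is $(k^+,r)$-good for $t\in I$.

If $|t-s|\le2r$ for some $s\in S$, take $R=g_sQ$. On $I(s,3r)$ we have $|g_s^{(i)}|\le C\lambda^i$. So $\|R\|_q$ is moderate and $|(R-P)^{(l')}|\le C\lambda^{l'+1}$. Taylor's formula at $s$ gives, for $i\le k^+$,
$$|(R-P)^{(i)}|\le C\bigl(\lambda^{-l'}+\lambda^{l'+1}r^{l'-i}\bigr)\le C\lambda^{-2k^+-1}\le r^{k^+}.$$
If $\dist(t,S)>2r$, then $|P|\ge r^{2l+1}$ on $I(t,r)$ by (1). By step 2 this interval is even $(k^+,r^{2l+1})$-good.

\smallskip
Finally, steps 3 and 1 show that $\R$ is $(p+2,\ep)$-good.
\end{proof}

\section{Smooth lifting of curves over invariants}

\begin{stm}{6.1. Lemma. Approximate lifts}
Let the representation be slice-connected, let $c:\R\to\si(V)$ be smooth with compact support, and let $q,M\in\mathbb N$. For all small $\ep$ there is a smooth $Q:\R\to V$ with $\|Q\|_q\le1/\ep$ and $\od(Q,c)\le\ep^M$.
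\end{stm}

\begin{proof}
We may assume $G$ connected. Put $r=\ep^{1/(q+1)}$. Apply 4.1 with radius $4r$ and a large exponent, then 3.5(1) and the Cauchy estimates. On each interval $[(j-1)r,(j+1)r]$, $j\in\mathbb Z$, we get a curve $Q_j$ with $|Q_j^{(i)}|\le Cr^{-i}$ for $i\le q$. By 2.1 it satisfies $\od(Q_j,c)\le\ep^{M+1}$, if the exponent was large enough. Glue $Q_j$ to $Q_{j+1}$ on $[jr,(j+1)r]$ by 5.1, rescaled and with $p=q$. The result has $\|Q\|_q\le Cr^{-q}$ and $\od(Q,c)\le C\ep^{M+1}$.
\end{proof}

\hd{6.2. The obstruction}
Suppose that $H=G_v$ and $H^0$ have different orbits in $N_v$. Then there are $\gamma\in H$ and a nonzero complex $H^0$-invariant polynomial $\varphi$ on $N_v$ with $\varphi\circ\gamma=\zeta\varphi$ and $\zeta\ne1$. Decompose $w\in N_v$ as $w_0+\sum_{0<\theta<1}w_\theta$, where $\gamma w_\theta=e^{2\pi i\theta}w_\theta$. Using principal branches, put
$$P_\ep(t)=\ep w_0+\sum_{0<\theta<1}(t-i\ep)^\theta(t+i\ep)^{1-\theta}w_\theta=\ep P_1(t/\ep).$$
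Since $\overline{w_\theta}=w_{1-\theta}$, this is a curve in $N_v$ for real $t$. In each monomial of an $H$-invariant polynomial the $\theta$'s add up to an integer. So the $H$-invariants of $P_\ep(t)$ are polynomials in $(t,\ep)$.

The linear mapping $w\mapsto P_1(0)$ is invertible, so we can choose $w$ with $\varphi(P_1(0))\ne0$. Then $\varphi\circ P_1$ is not a polynomial, because continuation around $t=i$ multiplies it by $\zeta$.

\begin{stm}{Lemma}
Let $\ep_j\to0$. There are no $C^1$ curves $R_j(t)\in HP_{\ep_j}(t)$, on a fixed neighborhood of $0$, such that $R_j'(\ep_ju)-R_j'(0)\to0$ locally uniformly in $u\in\R$.
\end{stm}

\begin{proof}
Otherwise a subsequence of $R_j(\ep_ju)/\ep_j\in HP_1(u)$ converges to an affine curve $A(u)\in HP_1(u)$. Since $H/H^0$ is finite, there is $h\in H$ with $hA(u)\in H^0P_1(u)$ for infinitely many $u\in[0,1]$. Then the analytic function $\varphi\circ P_1$ equals the polynomial $\varphi\circ hA$, a contradiction.
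\end{proof}

\begin{stm}{6.3. Theorem. Global smooth lifts}
For an orthogonal representation of a compact Lie group $G$ on $V$ the following are equivalent.
\begin{enumerate}
\item[(1)] For each $v\in V$, the groups $G_v$ and $G_v^0$ have the same orbits in $N_v$.
\item[(2)] Every smooth curve in $\si(V)$, defined on an open interval, has a smooth lift.
\item[(3)] Every smooth curve $\R\to\si(V)$ has a $C^2$ lift.
\item[(4)] Every polynomial curve $\R\to\si(V)$ has a polynomial lift.
\end{enumerate}
If they fail, then for each modulus of continuity $\omega$ there is a smooth curve with no lift of class $C^{1,\omega}$ near $0$.
\end{stm}

\begin{proof}
(1) implies (4) by 3.5, and (2) implies (3).

\smallskip
(1) implies (2). We may assume $G$ connected. By 2.4 local lifts suffice. Replacing $c$ by $\chi\cdot c$ with a cutoff $\chi$, we may assume that $c$ is defined on $\R$ and has compact support. Let $N(p)$ be the number from 5.3, chosen increasing in $p$. A smooth $P:\R\to V$ is of \emph{type $(p,\ep)$} if
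$$\|P\|_{N(p)}\le1/\ep,\qquad\od(P,c)\le\ep^{N(p)+1}.$$
We claim that there are $\ep_p\in(0,\frac13)$ and $B_p\ge2$ with this property. If $P$ is of type $(p,\ep)$ and $\ep\le\ep_p$, then there is a curve $R$ of both types $(p,\ep^{B_p})$ and $(p+1,\ep^{B_p})$ with $\|R-P\|_p\le2\ep$.

Put $N=N(p)$ and $q=N(p+1)$. Mollify $P$ on the scale $\ep^{N+2}$. This gives $\tilde P$ with
$$\|\tilde P\|_N\le1/\ep,\qquad\|\tilde P-P\|_p\le\ep^{N+1},\qquad\|\tilde P\|_q\le\Lambda:=\ep^{-A},$$
where $A=q(N+2)+2$. Take $B\ge1$ from 5.3 and put $B_p=AB$. By 6.1 there is $Q$ with $\|Q\|_q\le1/\ep$ and $\od(Q,c)\le\ep^{B_p(q+1)}$. Then $\od(\tilde P,Q)\le3\ep^{N+1}\le\ep^N$, so 5.3 applies to $\tilde P$ and $Q$. The resulting curve has $\|R\|_q\le\ep^{-B_p}$ and $\od(R,c)=\od(Q,c)$. This proves the claim.

By 6.1 there is a curve of type $(1,\ep)$ with $\ep\le\ep_1$. Apply the claim repeatedly. Keep $p$ fixed until $\ep$ has dropped below $\ep_{p+1}$, and then pass to $p+1$. In this process $p\to\infty$, and $\ep$ is at least squared at each step. So the curves converge in every $C^p$, and the limit is a smooth lift of $c$.

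\smallskip
Now suppose that (1) fails at $v$, and take $P_\ep$ from 6.2. The curve $\si(v+P_\ep(t))$ is polynomial, and its first component has degree at most $2$. If (4) held, it would have an affine lift, with coefficients bounded for $\ep\le1$. We may assume that this lift passes through $v+P_\ep(0)$ at $t=0$. For small $\ep$ it stays in a slice chart at $v$ for $t$ in a fixed neighborhood of $0$. Its $w$-component lies in $HP_\ep(t)$ and has a second derivative bounded uniformly in $\ep$. This contradicts 6.2.

It remains to prove the last assertion, which also shows that (3) fails. We may assume $\omega(t)\ge t$. Put $t_j=2^{-j}$, $\ell_j=2^{-j-3}$, $a_j=2^{-j^2}$, and choose $\ep_j>0$ with $\omega(\sqrt{\ep_j})\le a_j$. Let $\chi$ be a cutoff supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Put
$$w(t)=\sum_{j\ge1}a_j(\chi P_{\ep_j})\Bigl(\frac{t-t_j}{\ell_j}\Bigr),\qquad c=\si(v+w).$$
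The terms have disjoint supports, and the invariants of $P_\ep(s)$ are polynomials in $(s,\ep)$. So $c$ is smooth. Suppose that it has a $C^{1,\omega}$ lift near $0$, which we may take through $v$. Let $\tilde w$ be its $w$-component. For large $j$ and $|s|\le1$ the curve $R_j(s)=\tilde w(t_j+\ell_js)/a_j$ lies in $HP_{\ep_j}(s)$, and
$$|R_j'(\ep_ju)-R_j'(0)|\le C\ell_j\,\omega(\ep_j|u|)/a_j\to0$$
locally uniformly in $u$. Again this contradicts 6.2.
\end{proof}

Condition (1) holds whenever all isotropy groups are connected. It fails for every nontrivial action of a finite group.

\begin{stm}{6.4. Corollary}
On any open interval:
\begin{enumerate}
\item[(1)] Each nonnegative smooth function is a sum of two squares of smooth functions.
\item[(2)] Each smooth curve of monic polynomials of degree $k$ with all roots real is the characteristic polynomial of a smooth curve of real symmetric $k\times k$ matrices.
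\item[(3)] Each smooth curve of real positive semidefinite $k\times k$ matrices has the form $X^\top X$, with a smooth curve $X$ of real $(k+1)\times k$ matrices.
\end{enumerate}
\end{stm}

\begin{proof}
(1) is the case $k=1$ of (3).

For (2) let $O(k)$ act on symmetric matrices by conjugation. The slice representations are products of representations of the same kind. In each of them the orthogonal and the special orthogonal group have the same orbits, since every symmetric matrix commutes with a reflection.

For (3) let $O(k+1)$ act on $k$ vectors in $\R^{k+1}$. The entries of $X^\top X$ generate the invariants. Up to trivial summands, the slice representations are those of $O(j+1)$ on $j$ vectors in $\R^{j+1}$. Any $j$ such vectors are fixed by a reflection. So 6.3(1) holds in both cases.
\end{proof}

\begin{stm}{6.5. Corollary. Arbitrary representations}
Let $E\subset V$ be the set of points whose slice representation is not slice-connected. Let $c$ be a smooth curve in $\si(V)$. If the distance from the orbit $c(t)$ to $E$ vanishes to infinite order at no $t$, then $c$ has a smooth lift.
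\end{stm}

\begin{proof}
We use induction on the size of $G$. By 2.4 it suffices to lift near one point, say $t=0$. We may assume $V^G=0$, and by 6.3 also $E\ne\emptyset$. Then $E$ is an invariant cone containing $0$, so $c_1$ is not flat at $0$. By \cite[3.3, 3.4]{AKLM} we have $c=t^r\cdot c_{(r)}$, with $c_{(r)}$ smooth and $c_{(r)}(0)=\si(v)\ne0$. The curve $c_{(r)}$ still satisfies the hypothesis near $0$. For small $w\in N_v$, the point $v+w$ lies in $E$ exactly if $w$ lies in the corresponding set for $(G_v,N_v)$. So the reduced curve satisfies the hypothesis too, and it lifts by induction.
\end{proof}

\section{Twice differentiable lifting of curves over invariants}

In this section the representation is arbitrary. The \emph{speed} of a curve $c$ in $\si(V)$ is
$$s_c(t)=\limsup_{h\to0}\od(c(t+h),c(t))/|h| .$$
We use the Lipschitz estimate of Parusi\'nski and Rainer \cite[Theorem 1]{PR}. If $c$ is $C^d$ near $[-1,1]$, then, with norms over $[-1,1]$,
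\begin{equation}\tag{$*$}
s_c(0)\le C\max_i\|c_i\|_d^{1/d_i}.
\end{equation}

\begin{stm}{7.1. Lemma. Slow lifts}
Let $c$ have local twice differentiable lifts on an open set $U\subset\R$, and let $\beta>s_c$ be continuous on $U$. Then $c$ has a twice differentiable lift $\bar c$ on $U$ with $|\bar c'|<\beta$.
\end{stm}

\begin{proof}
By 2.4 there is a twice differentiable lift $R$ on $U$. A slice chart at $R(t)$ shows that the component of $R'(t)$ normal to the orbit has length $s_c(t)$. So there is $X\in\mathfrak g$ with $|R'+XR|<\beta$ at $t$, hence near $t$. The condition is convex in $X$, so a partition of unity gives a smooth $X:U\to\mathfrak g$ which satisfies it everywhere. Solve $g^{-1}g'=X$ and put $\bar c=gR$.
\end{proof}

\begin{stm}{7.2. Theorem. Twice differentiable lifts}
For every orthogonal representation of a compact Lie group, each curve $c$ of class $C^{2d}$ in $\si(V)$, defined on an open interval, has a twice differentiable lift.
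\end{stm}

\begin{proof}
We keep $d\ge2$ fixed and use induction on the size of $G$. We may assume $V^G=0$. Let $F$ be the closed set where $c_1$ and its first four derivatives vanish.

\step1 Near points with $c(t)\ne0$ there are twice differentiable lifts, by 2.2 and induction.

\step2 Let $t=0$ be a zero of $c$ outside $F$. It is an isolated zero. Since $c_1=O(t^2)$, we have $c_i=O(|t|^{d_i})$. So the curve $t^{-1}\cdot c$ is of class $C^d$. It suffices to find a $C^1$ lift $u$ of it which is twice differentiable for $t\ne0$. Indeed, $(tu)'=u+tu'$ is then differentiable at $0$ as well.

Reduce $t^{-1}\cdot c$ to the slice at its value at $0$, and split off the fixed vectors. We are left with a $C^d$ curve $e$ such that $e(0)=0$, in a representation without fixed vectors. By Taylor's formula $\tilde e=t^{-1}\cdot e$ is continuous, and $t^j\tilde e^{(j)}\to0$ for $1\le j\le d$. Reduce $\tilde e$ to the slice at a point $x$ over $\tilde e(0)$. The resulting curve $b$ satisfies $t^jb^{(j)}\to0$ for $0\le j\le d$. Apply ($*$) to $s\mapsto b(t+ts/2)$; this gives $s_b(t)=o(1/|t|)$.

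For $t\ne0$ the curve $b$ inherits local twice differentiable lifts from step 1. By 7.1 it has a twice differentiable lift $w$ for $t\ne0$ with $tw'\to0$, and $w\to0$ because $b\to0$. Then $t(x+w(t))$ is a $C^1$ lift of $e$, twice differentiable for $t\ne0$. This gives $u$.

\step3 At the points of $F$ all derivatives of $c_i$ of order at most $2d_i$ vanish, since $|c_i|\le Cc_1^{d_i/2}$. Let $t\notin F$ and $h=\dist(t,F)$. The curves $s\mapsto h^{-2}\cdot c(t+hs)$ tend to $0$ in $C^d[-1,1]$ as $h\to0$, locally uniformly in $t$. So $s_c(t)=o(h)$ by ($*$). By steps 1 and 2 and by 7.1, there is a twice differentiable lift $\bar c$ outside $F$ with $\bar c'(t)=o(\dist(t,F))$. Also $|\bar c|=\sqrt{c_1}=o(\dist(t,F)^2)$. Extended by $0$, the curve $\bar c$ is twice differentiable at the points of $F$, with both derivatives zero.
\end{proof}

\end{document}
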